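\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem*{que*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\varepsilon}

\title{Structural instability of commuting circle diffeomorphisms\\ and of foliations by planes}
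\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that commuting $C^r$ circle diffeomorphisms, one of which has an irrational rotation number, are $C^r$-limits of simultaneously linearizable ones, for every $2\le r\le\infty$ and with no arithmetic condition. We deduce that codimension-one foliations without holonomy are $C^r$-limits of fibrations. Hence no foliation of $\T^3$ by planes is structurally stable, which answers a question of Rosenberg and Roussarie.
\end{abstract}

\section{Introduction}

Structural stability is one of the oldest themes of dynamics, and the circle is its first testing ground. Let $\T=\R/\Z$ and let $R_t$ be the rotation by $t$. All circle diffeomorphisms below preserve the orientation, and $\rho$ denotes the rotation number. If $\rho(f)$ is irrational, then $\rho(R_t\circ f)\ne\rho(f)$ for every small $t\ne0$, so $f$ is not stable.

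For a group action this argument breaks down, because the perturbation has to respect the relations of the group. The difficulty is already present for two commuting diffeomorphisms. In 1975, Rosenberg and Roussarie \cite{RR} asked whether $\T^3$ carries a structurally stable foliation by planes. Bonatti and Eynard-Bontemps \cite[Question 1]{BE} state the underlying problem as follows, and record it as open in every $C^r$ topology; see also \cite{BG} and \cite[Section 8]{Na18}.

\begin{que*}
Are there $r\ge1$ and commuting $C^r$ circle diffeomorphisms $f,g$ with irrational rotation numbers, such that every commuting pair $C^r$-close enough to $(f,g)$ is topologically conjugate to $(f,g)$?
\end{que*}

We show that the answer to both questions is negative for all $r\in\{1,2,\dots,\infty\}$.

\subsection{Approximation by linearizable actions}

A \emph{$C^r$ action} of $\Z^d$ on $\T$ is a tuple $(f_1,\dots,f_d)$ of commuting $C^r$ diffeomorphisms. We call it \emph{free} if the identity is the only diffeomorphism in the group $\langle f_1,\dots,f_d\rangle$ that has a fixed point. By Denjoy's theorem, an action with $r\ge2$ is free as soon as one $\rho(f_i)$ is irrational. It is then conjugate to rotations, but the conjugacy may be singular, even for analytic $f_i$.

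\begin{Main}\label{main1}
Let $1\le r\le\infty$ and let $(f_1,\dots,f_d)$ be a free $C^r$ action on $\T$. There are real-analytic diffeomorphisms $h_n$ of $\T$ such that
\[
h_n\circ R_{\rho(f_i)}\circ h_n^{-1}\longrightarrow f_i\quad\text{in the $C^r$ topology},\qquad i=1,\dots,d.
\]
In particular, this holds whenever $r\ge2$ and some $\rho(f_i)$ is irrational.
\end{Main}

We stress two features of Theorem \ref{main1}. Firstly, the rotation numbers are arbitrary. Secondly, no derivative is lost. For finite $r$, the linearization theorems do not give this even for Diophantine rotation numbers, since their conjugacies are less regular than the action. Nor can one begin by smoothing the $f_i$, since this destroys commutativity. That free $C^r$ actions are limits of smooth ones is part of the conclusion.

The rotation numbers of a linearizable action can be moved at will, and this settles the Question.

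\begin{cor}\label{cor.stab}
Let $1\le r\le\infty$. A $C^r$ action of $\Z^d$ on $\T$ with an irrational rotation number is never $C^r$ structurally stable. If $r\ge2$, it is a $C^r$-limit of analytic actions with finite image.
\end{cor}

The case $r=2$ of Theorem \ref{main1} answers Questions 1 and 3 of Eynard-Bontemps and Navas \cite{EN}. Together with their work, it gives the following.

\begin{cor}\label{cor.conn}
The space of $C^2$ actions of $\Z^d$ on $\T$ is connected.
\end{cor}

\subsection{Foliations without holonomy}

Let $M$ be a closed connected manifold. We say that $C^r$ codimension-one foliations $\cF_n$ \emph{converge to $\cF$ in the $C^r$ topology} if they are locally defined by submersions to $\R$ which converge in $C^r$ to submersions defining $\cF$. The tangent hyperplane fields then converge in $C^{r-1}$.

By Sacksteder's theorem \cite{Sa}, a $C^2$ foliation without holonomy is topologically equivalent to one defined by a closed $1$-form. By Tischler's theorem \cite{Ti}, the latter is a limit of fibrations. Since the equivalence need not be differentiable, this route only leads to $C^0$ approximation of the original foliation, cf.\ \cite{ET}. We obtain approximation in its own class.

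\begin{Main}\label{main2}
Let $1\le r\le\infty$. Every $C^r$ codimension-one foliation of $M$ without holonomy is a $C^r$-limit of smooth fibrations of $M$ over the circle.
\end{Main}

A foliation by planes has no holonomy, and it is not homeomorphic to a foliation with compact leaves. We thus get the answer to the question of \cite{RR}.

\begin{cor}
For $1\le r\le\infty$, no $C^r$ foliation of $\T^3$ by planes is $C^r$ structurally stable. The same holds for every codimension-one foliation of a closed manifold that has no holonomy and has a noncompact leaf.
\end{cor}

\subsection{More history and comments}

For $d=1$ and $r=\infty$, Theorem \ref{main1} is due to Yoccoz \cite{Y95}, the Diophantine case being the Herman--Yoccoz theorem \cite{He,Y84}. For $d\ge2$ and $r=\infty$, Moser \cite{Mo} (locally) and Fayad and Khanin \cite{FK} (globally) proved smooth linearization under a simultaneous Diophantine condition. Benhenda \cite{Be} obtained the approximation for smooth pairs when one rotation number lies in a certain residual set. The remaining smooth case is raised in the introduction of \cite{BE}. Recently, Petkovi\'c \cite{Pe} developed a simultaneous renormalization of commuting pairs to study rigidity under arithmetic conditions. In class $C^1$, the case $d=1$ is contained in the work of Bonatti and Guelman \cite{BG}.

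One may also ask for the opposite approximation, in which conjugates of the action tend to rotations. This holds in classes $C^1$ and $C^{1+ac}$ by work of Navas, and has been announced in class $C^\infty$ by Avila and Krikorian; see \cite{EN} for an account. Without control of the conjugacies, it does not produce perturbations of the given action.

Our strategy has a parallel in the work of Hou, Pan and Zhou \cite{HPZ} on quasi-periodic $\mathrm{SO}(3,\R)$-cocycles. They show that an analytic cocycle of degree zero is accumulated by reducible ones, for every irrational frequency. Their idea is that convergence of renormalization, with no rate, is enough, provided it is paired with a local theorem whose smallness condition is independent of the frequency.

On the circle, convergence of renormalization is a theorem of Herman. It implies that the topological conjugacy is almost affine at suitable scales (Section \ref{s.pre}). The local step of \cite{HPZ} is an analytic KAM scheme. Ours is a polynomial change of chart, computed from finitely many averages of the conjugacy (Section \ref{s.one}). It solves no cohomological equation, and it depends on the conjugacy alone, so it serves all generators at once. We iterate it from coarse to fine scales (Section \ref{s.iter}), in the spirit of the Campanato--Caffarelli approach to Schauder estimates \cite{Ca}. The main results are deduced in Section \ref{s.main}. The case $r=1$ is elementary and is treated in the appendix. We do not address stability in the real-analytic topology.

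\section{Preliminary}\label{s.pre}

\subsection{Lifts and continued fractions}

Let $\cD^r$ be the group of increasing $C^r$ diffeomorphisms of $\R$ (homeomorphisms if $r=0$) commuting with $R_1:x\mapsto x+1$. It is a topological group in the $C^r$ topology. Lifts of commuting circle diffeomorphisms commute, and we work with lifts.

In this section we fix $f\in\cD^2$ with $\alpha=\rho(f)$ irrational. By Denjoy's theorem there is $K\in\cD^0$ with $f\circ K=K\circ R_\alpha$. Every $g\in\cD^0$ commuting with $f$ then satisfies
\begin{equation}\label{conj}
g\circ K=K\circ R_{\rho(g)}.
\end{equation}
Let $p_n/q_n$ be the convergents of $\alpha$ and $\beta_n=|q_n\alpha-p_n|$. The sequence $\beta_n$ decreases to $0$, and
\begin{equation}\label{best}
\operatorname{dist}(i\alpha,\Z)\ge\beta_{n-1}\qquad\text{for }0<|i|<q_n.
\end{equation}

\subsection{Renormalization}

Put $F_n=K\circ R_{\beta_n}\circ K^{-1}$, which is $f^{q_n}-p_n$ or its inverse. Up to rescaling, the pair $(F_{n-1},F_n)$ is the $n$-th renormalization of the $\Z^2$-action generated by $R_1$ and $f$. Define
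\[
m_n(x)=F_n(x)-x>0,\qquad \mu_n(x)=\frac{m_n(x)}{m_{n-1}(x)}\in(0,1).
\]
The renormalizations approach translations in the following sense \cite[Chapter VII]{He}; see \cite{NT} for a short proof.

\begin{thm}[Herman]\label{herman}
If $f\in\cD^2$ has irrational rotation number, then $Df^{q_n}\to1$ uniformly. Equivalently, $\delta_n:=\sup|Dm_n|\to0$.
\end{thm}

Where $\mu_n$ is small, $F_n$ behaves like a translation for a longer time.

\begin{lem}\label{long}
Fix $B\ge1$. Uniformly in $y\in\R$ and $|s|\le B\mu_n(x)^{-1/4}$, where $x=K(y)$, we have
\[
|K(y+s\beta_n)-x-s\,m_n(x)|\le\big(2+o(1)|s|\big)\,m_n(x)\qquad\text{as }n\to\infty.
\]
\end{lem}

\begin{proof}
Here $C$ depends only on $f$, and $n$ is large. Let $g=f^{\pm1}$ be such that $DF_n=Dg^{q_n}$, and let $I=[F_{n-1}^{-1}(x),F_{n-1}(x)]$. By \eqref{best}, $\sum_{0\le i<q_n}|g^i(I)|\le2$. As $\log Dg$ is Lipschitz, the iterates $g^i$, $i\le q_n$, have bounded distortion on $I$, so that $Dg^i\le C|g^i(I)|/|I|$ there. From
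\[
D\log DF_n=\sum_{0\le i<q_n}(D\log Dg)\circ g^i\cdot Dg^i
\]
we get $|D^2m_n|\le C/m_{n-1}(x)$ on $I$. By Theorem \ref{herman}, $I$ contains the interval of radius $m_{n-1}(x)/2$ about $x$. Since $m_n>0$, Taylor's formula gives
\[
t\,|Dm_n(x)|\le m_n(x)+Ct^2/m_{n-1}(x)\qquad\text{for }0<t\le m_{n-1}(x)/2.
\]
Taking $t=\frac12(m_n(x)m_{n-1}(x))^{1/2}$, we find $|Dm_n|\le C\mu_n^{1/2}$ at every point. Hence
\begin{equation}\label{glaeser}
|Dm_n|\le C\delta_n^{1/2}\mu_n^{1/4}.
\end{equation}

Write $\mu=\mu_n(x)$, and let $I'$ be the interval of radius $2(B+1)\mu^{-1/4}m_n(x)$ about $x$. This radius is at most $2(B+1)m_{n-1}(x)$, so $m_{n-1}\ge m_{n-1}(x)/2$ on $I'$ by Theorem \ref{herman}. On the component of $I'\cap\{m_n\le2m_n(x)\}$ containing $x$ we thus have $\mu_n\le4\mu$, and \eqref{glaeser} yields
\[
|m_n-m_n(x)|\le C(B+1)\delta_n^{1/2}m_n(x).
\]
For large $n$ this component is therefore all of $I'$. It follows that
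\[
K(y+i\beta_n)=F_n^i(x)=x+i\,m_n(x)(1+o(1))
\]
for all integers $|i|\le(B+1)\mu^{-1/4}$. We conclude by monotonicity of $K$.
\end{proof}

\subsection{Geometry of the conjugacy}

We isolate the only property of $K$ that will be used. Given $\theta\in(0,1)$ and $y_0\in\R$, put $x_0=K(y_0)$ and, for $j\in\Z$,
\begin{equation}\label{resc}
\ell_j=K(y_0+\theta^j)-x_0,\qquad k_j(s)=\frac{K(y_0+\theta^js)-x_0}{\ell_j},\quad s\in[-2,2].
\end{equation}
We call $j$ a \emph{level}. Functions of $s\in[-2,2]$ are measured in the sup norm.

\begin{defn}\label{def.aff}
A homeomorphism $K\in\cD^0$ is \emph{affine at fine scales} if for all $0<\theta<1/10$ and $0<\e<\theta/2$ there is an infinite set $\cJ\subset\N$ with the following property. For every $y_0$ and all consecutive elements $a<b$ of $\cJ$, there is an integer $1\le\nu\le b-a$ such that
\begin{gather}
\theta^{4\nu}<2\ell_b/\ell_a\le\theta^{4(\nu-1)},\label{A1}\\
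\|k_j-\id\|\le\e\qquad\text{for }j=a\text{ and for }b-\nu\le j\le b.\label{A2}
\end{gather}
\end{defn}

So $K$ may be far from affine at some levels between $a$ and $b$. But a run of good levels always follows, with length proportional to $\log(\ell_a/\ell_b)$. Since $\ell_{j+1}/\ell_j=k_j(\theta)$, we have
\begin{equation}\label{ratio}
\theta/2\le\ell_{j+1}/\ell_j\le2\theta\qquad\text{whenever }\|k_j-\id\|\le\e.
\end{equation}

\begin{prop}\label{prop.aff}
The conjugacy $K$ of $f$ is affine at fine scales.
\end{prop}

\begin{proof}
Let $A=10/\e$ and apply Lemma \ref{long} with $B=2A\theta^{-3}$. There is $n_0$ such that, if $n\ge n_0$ and $L=\theta^j/\beta_n$ satisfies
\begin{equation}\label{range}
A\le L\le A\theta^{-3}\mu_n(x_0)^{-1/4},
\end{equation}
then $K(y_0+\theta^js)-x_0=L\,m_n(x_0)(s+e(s))$ on $[-2,2]$, with $|e|\le3/A$. In that case $\|k_j-\id\|\le10/A=\e$.

Define $j(n)$ by $A\le\theta^{j(n)}/\beta_n<A/\theta$, and let $\cJ=\{j(n):n\ge n_0\}$. Every level $j(n)\in\cJ$ satisfies \eqref{range}. Let $a<b$ be consecutive in $\cJ$, so that $a=j(n-1)$ and $b=j(n)$ for some $n>n_0$. The preceding formula at $s=1$, together with \eqref{ratio} at level $a$, gives
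\[
\theta\mu_n(x_0)\le2\ell_b/\ell_a\le4\theta<1.
\]
Thus \eqref{A1} defines an integer $\nu\ge1$, and $\theta^{-(\nu-1)}\le(\theta\mu_n(x_0))^{-1/4}$. Consequently \eqref{range} holds for $b-\nu\le j\le b$, which proves \eqref{A2}. Finally, if $\nu>b-a$, then \eqref{ratio} and \eqref{A1} would give $2(\theta/2)^{b-a}\le\theta^{4(b-a)}$, which is false.
\end{proof}

\section{Local results I. One scale}\label{s.one}

In this section we study a single change of chart, at a level where $K$ is close to affine. No frequency appears.

Fix an integer $r\ge2$ and put $N=4r$. Choose smooth functions $\phi_0,\dots,\phi_N$ supported in $[-1,1]$, for instance polynomials times a bump function, such that
\begin{equation}\label{dual}
\int\phi_i(s)s^l\,ds=\delta_{il},\qquad0\le i,l\le N.
\end{equation}
Choose also a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. In Sections \ref{s.one} and \ref{s.iter}, constants $C$ depend only on $r$ and these choices.

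\subsection{Spaces and norms}

Let $\cB=C^r([-1,1],\R)$, with variable $z$ and norm $\|q\|=\sum_{i\le r}\sup|\partial_z^iq|/i!$. It is a Banach algebra, and $\|z\|=2$. There is $W\ge1$ such that, for all $c>0$ and all $q,q'\in\cB$ within distance $1/2$ of $1$,
\begin{equation}\label{cut}
\|\chi(cq)\|\le W,\qquad\|\chi(cq)-\chi(cq')\|\le W\|q-q'\|.
\end{equation}
Indeed, both functions vanish when $c\ge4$, and the chain rule applies when $c\le4$.

Let $\cA$ be the Banach algebra of series
\[
\psi(z,\xi)=\sum_{i\ge0}\psi^{(i)}(z)\,\xi^i,\qquad\psi^{(i)}\in\cB,\qquad\|\psi\|=\sum_{i\ge0}4^i\|\psi^{(i)}\|<\infty.
\]
We view $\psi$ as a family of charts in $\xi$, depending on the parameter $z$. If $\zeta,\zeta'\in\cB$ have norm at most $3$, substitution for $\xi$ satisfies
\begin{equation}\label{subst}
\|\psi(\cdot,\zeta)\|\le\|\psi\|,\qquad\|\psi(\cdot,\zeta)-\psi(\cdot,\zeta')\|\le C\|\psi\|\,\|\zeta-\zeta'\|.
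\end{equation}
Let $\cA_1$ be the set of $\psi$ with $\psi^{(0)}=0$ and $\psi^{(1)}=1$. When $\psi^{(1)}$ is invertible, put $[\psi]=(\psi-\psi^{(0)})/\psi^{(1)}\in\cA_1$.

For $0<\lambda\le1$ and $\psi\in\cA_1$, let $Z_\lambda\psi(z,\xi)=\lambda^{-1}\psi(z,\lambda\xi)$. If $\Pi$ denotes the projection onto the terms of degree greater than $N$, then
\begin{equation}\label{zoom}
\|Z_\lambda\psi-Z_\lambda\psi'\|\le\lambda\|\psi-\psi'\|,\qquad
\|\Pi(Z_\lambda\psi-Z_\lambda\psi')\|\le\lambda^N\|\psi-\psi'\|.
\end{equation}

\subsection{The change of chart}

Let $\tau\in(0,1]$. For $\psi\in\cA$ and a continuous $k:[-2,2]\to[-3,3]$, define $c_i=c_i(\psi,k)\in\cB$ by
\[
c_i(z)=\int\phi_i(s-\tau z)\,\psi(z,k(s))\,ds,\qquad0\le i\le N.
\]
Given a weight $w\in\cB$, set
\begin{equation}\label{defU}
U(\psi,k,w)=\Big[v-w\sum_{i=2}^N\frac{c_i}{c_1}v^i\Big],\qquad v=\frac{\psi-c_0}{c_1}.
\end{equation}

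\begin{prop}\label{one}
There are $\e_0>0$ and $C_0\ge1$, independent of $\tau$, such that the following holds for $\e\le\e_0$. Let $\psi,\psi'\in\cA_1$ be within $\e$ of $\xi$, let $k,k'$ be within $\e$ of $\id$, and let $\|w\|,\|w'\|\le W$. Put $\Delta=\|\psi-\psi'\|+\|k-k'\|$.
\begin{enumerate}
\item $\|c_1(\psi,k)-1\|\le C_0\e$ and $\|c_1(\psi,k)-c_1(\psi',k')\|\le C_0\Delta$.
\item $U(\psi,k,w)$ is well defined and lies within $C_0\e$ of $\xi$, and
\[
\|U(\psi,k,w)-U(\psi',k',w')\|\le C_0(\Delta+\|w-w'\|).
\]
\item If $\psi=Z_\lambda\Psi$ and $\psi'=Z_\lambda\Psi'$ with $\Psi,\Psi'\in\cA_1$, then
\[
\|U(\psi,k,1)-U(\psi',k',1)\|\le C_0(\lambda^N+\e)\|\Psi-\Psi'\|+C_0\|k-k'\|.
\]
\item Each $\psi(z,\cdot)$ is strictly increasing on $[-3,3]$. If $\tau=1$, the equation $\psi(z,\zeta(z))=c_0(z)$ has a solution $\zeta\in\cB$ with $\|\zeta-z\|\le1/4$. The corresponding solution for $(\psi',k')$ satisfies $\|\zeta-\zeta'\|\le C_0\Delta$.
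\end{enumerate}
\end{prop}

\begin{proof}
The functions $z\mapsto\phi_i(s-\tau z)$ are bounded in $\cB$, uniformly in $s$ and $\tau$, and vanish for $|s|\ge2$. By \eqref{subst}, $c_i(\cdot,k):\cA\to\cB$ is a bounded linear operator, which is Lipschitz in $k$ for the operator norm. Note that $k$ is never differentiated. By \eqref{dual}, at $(\psi,k)=(\xi,\id)$ we have
\[
c_0=\tau z,\qquad c_1=1,\qquad c_2=\dots=c_N=0.
\]
This proves (1), and shows that $U(\xi,\id,w)=\xi$ for every $w$.

Formula \eqref{defU} builds $U$ from $\psi,c_0,\dots,c_N,w$ by bounded linear maps, products, and inversions of elements close to $1$. As a function of these variables, it has bounded first and second derivatives in the region considered, if $\e_0$ is small. This proves (2), as well as
\begin{equation}\label{DU}
\|D_\psi U(\psi,k,1)-\mathcal L\|\le C\e,\qquad\text{where }\mathcal L=D_\psi U(\xi,\id,1).
\end{equation}
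At $(\xi,\id,1)$, the derivative in $\psi$ of the expression inside the brackets in \eqref{defU} is
\[
X\longmapsto X-\sum_{i=0}^Nc_i(X,\id)\,(\xi-\tau z)^i.
\]
If $X$ has degree at most $N$ in $\xi$, then by \eqref{dual} $c_i(X,\id)$ is the coefficient of $(\xi-\tau z)^i$ in $X$, so $X$ is sent to $0$. Therefore $\mathcal L=\mathcal L\circ\Pi$. Now (3) follows from \eqref{zoom}, \eqref{DU}, the mean value inequality and (2).

The monotonicity in (4) follows from \eqref{subst} applied to $\psi-\xi$. For the same reason, $\zeta\mapsto c_0-(\psi-\xi)(\cdot,\zeta)$ maps the ball $\|\zeta-z\|\le1/4$ to itself and is $\frac12$-Lipschitz there. This map changes by at most $C\Delta$ when $(\psi,k)$ is replaced by $(\psi',k')$, and hence so does its fixed point.
\end{proof}

\section{Local results II. Iteration over scales}\label{s.iter}

The goal of this section is the following smoothing theorem.

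\begin{thm}\label{smooth}
Let $K\in\cD^0$ be affine at fine scales and let $2\le r<\infty$. Suppose that $g_i=K\circ R_{\rho_i}\circ K^{-1}$ belongs to $\cD^r$ for $i=1,\dots,d$. Then there is a sequence $K_J\in\cD^r$ such that $K_J\circ R_{\rho_i}\circ K_J^{-1}\to g_i$ in $C^r$ for every $i$.
\end{thm}

Let us explain the difficulty. We look for a smoothing of $K$ which commutes with translations of the source, and which commutes with left composition by $g_i$ up to an error $o(\ell^r)$, where $\ell$ is the local scale in the target. Convolution leaves an error $O(\ell^2)$, because it depends on the chart of the target. We will convolve in a chart which is built from $K$ level by level, and which almost forgets the initial chart.

\subsection{Construction of the charts}

Let $\theta$ be small, depending only on $r$ and the choices of Section \ref{s.one}. Let $\e=\theta^N$, and let $\cJ$ be given by Definition \ref{def.aff}. By discarding elements of $\cJ$, we may take $a_0=\min\cJ$ as large as we wish. For a polynomial $u$, put
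\[
c_i(u;y,j)=\int\phi_i(s)\,u\big(K(y+\theta^js)\big)\,ds.
\]

For every $y\in\R$ we define polynomials $u_{j,y}$, $j\ge a_0$, starting from $u_{a_0,y}(x)=x$. Let $a<b$ be consecutive in $\cJ$, and suppose that $u_{a,y}$ is known. Set
\begin{equation}\label{weights}
Q_a(y)=\frac{c_1(u_{a,y};y,b)}{c_1(u_{a,y};y,a)},\qquad
w_j(y)=\chi\big(\theta^{-4(b-j)}Q_a(y)\big),\quad a<j\le b.
\end{equation}
If $w_j(y)=0$, let $u_{j,y}=u_{j-1,y}$. Otherwise, with $c_i=c_i(u_{j-1,y};y,j)$, let
\begin{equation}\label{update}
u_{j,y}=v-w_j(y)\sum_{i=2}^N\frac{c_i}{c_1}v^i,\qquad v=\frac{u_{j-1,y}-c_0}{c_1}.
\end{equation}
The weights switch off the correction at the levels where $K$ may be far from affine. Finally, for $J\in\cJ$, let $K_J(y)$ be the solution $x$ of
\begin{equation}\label{defKJ}
u_{J,y}(x)=c_0(u_{J,y};y,J),\qquad K(y-\theta^J)\le x\le K(y+\theta^J).
\end{equation}
We will see that the denominators do not vanish and that this solution exists and is unique.

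By \eqref{dual}, $Q_a$, $v$ and equation \eqref{defKJ} do not change if the chart is composed on the left with a nonconstant affine map. So the charts only matter up to such maps. In particular $K_J(y+1)=K_J(y)+1$.

\subsection{Proof of Theorem \ref{smooth}}

Let $(g,\rho)$ be one of the pairs $(g_i,\rho_i)$. Fix $y_0\in\R$ and $J\in\cJ$, and use the notation \eqref{resc}. All estimates will be uniform in $y_0$ and $J$.

Let $P$ be the Taylor polynomial of degree $r$ of $g$ at $x_0$. It is a diffeomorphism on a neighborhood of $x_0$ of uniform size, and $P^{-1}(g(x))-x=o(|x-x_0|^r)$ uniformly. For $a_0$ large, we can define
\[
K^\sharp=P^{-1}\circ g\circ K\qquad\text{on }[y_0-2\theta^{a_0},y_0+2\theta^{a_0}].
\]
Then $K(\cdot+\rho)=P\circ K^\sharp$ on this interval. Hence, for $|y-y_0|\le\theta^J$, the polynomials
\[
u^\sharp_{j,y}=u_{j,y+\rho}\circ P
\]
obey the recursion \eqref{weights}--\eqref{update} with $K^\sharp$ in place of $K$, starting from $u^\sharp_{a_0,y}=P$. We mark the objects of this second recursion with $\sharp$.

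Put $k_j^\sharp(s)=(K^\sharp(y_0+\theta^js)-x_0)/\ell_j$, with the same $\ell_j$ as before. Since $\ell_a\to0$ uniformly, there are numbers $\omega_a\to0$, independent of $y_0$, such that
\begin{equation}\label{source}
\|k_j-k_j^\sharp\|\le\omega_a\,\ell_j^{r-1}\qquad\text{whenever }j\ge a\text{ and }\|k_j-\id\|\le\e.
\end{equation}
For $a_0$ large, $k_j^\sharp$ is within $2\e$ of $\id$ at all these levels.

For $a_0\le j\le J$, we write $y=y_0+\theta^Jz$ with $z\in[-1,1]$, and set
\[
\psi_j(z,\xi)=\big[u_{j,y}(x_0+\ell_j\xi)\big],\qquad
\psi_j^\sharp(z,\xi)=\big[u^\sharp_{j,y}(x_0+\ell_j\xi)\big],\qquad
E_j=\|\psi_j-\psi_j^\sharp\|.
\]
The two recursions approach each other at the rate we need.

\begin{prop}\label{iter}
If $\theta$ is small and $a_0$ is large, both recursions are well defined up to level $J$. For every $a\in\cJ$ with $a\le J$, the charts $\psi_a,\psi_a^\sharp$ belong to $\cA_1$ and are within $2C_0\e$ of $\xi$. For consecutive elements $a<b\le J$ of $\cJ$,
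\begin{equation}\label{contr}
\frac{E_b}{\ell_b^{r-1}}\le\frac12\,\frac{E_a}{\ell_a^{r-1}}+C\omega_a.
\end{equation}
\end{prop}

We postpone the proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{smooth}]
The length $\ell_{a_0}$ is bounded below uniformly in $y_0$, and $E_{a_0}\le4C_0\e$. Since $\omega_a\to0$, iterating \eqref{contr} gives $E_J=o(\ell_J^{r-1})$ as $J\to\infty$ in $\cJ$, uniformly in $y_0$.

Apply Proposition \ref{one}(4) to $(\psi_J,k_J)$ and $(\psi_J^\sharp,k_J^\sharp)$, and call the solutions $\zeta$ and $\zeta^\sharp$. We have $k_J(z-1)<\zeta(z)<k_J(z+1)$, and likewise for $\zeta^\sharp$. So \eqref{defKJ} has a unique solution, and
\[
K_J(y_0+\theta^Jz)=x_0+\ell_J\zeta(z),\qquad
K_J(y_0+\theta^Jz+\rho)=P\big(x_0+\ell_J\zeta^\sharp(z)\big).
\]
As $y_0$ is arbitrary and $\partial_z\zeta\ge3/4$, we conclude that $K_J\in\cD^r$. Moreover, by \eqref{source},
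\[
\|\zeta-\zeta^\sharp\|\le C_0\big(E_J+\omega_J\ell_J^{r-1}\big)=o(\ell_J^{r-1}).
\]
The map $\zeta^{-1}$ is defined on $[-1/2,1/2]$ and bounded in $C^r$ there. For $x$ near $x_0$ we have
\[
K_J\circ R_\rho\circ K_J^{-1}(x)=P(x+S(x)),\qquad
S(x)=\ell_J\,(\zeta^\sharp-\zeta)\circ\zeta^{-1}\Big(\frac{x-x_0}{\ell_J}\Big),
\]
and $D^iS(x_0)=o(\ell_J^{r-i})$ for $0\le i\le r$. Thus the $r$-jet of $K_J\circ R_\rho\circ K_J^{-1}$ at $x_0$ tends to that of $P$, which is that of $g$. The convergence is uniform in $x_0\in\R$. The same $a_0$, and hence the same $K_J$, serves for $g_1,\dots,g_d$.
\end{proof}

\subsection{Proof of the iteration estimate}

\begin{proof}[Proof of Proposition \ref{iter}]
We take $\theta$ so small that
\begin{equation}\label{theta}
2C_0\theta\le1,\qquad2C_0\e\le\e_0,\qquad2C_0^2\e\le\tfrac18,\qquad C_0\big((2\theta)^N+2\e\big)\le\theta^{N-1}.
\end{equation}
One more condition of this kind appears at the end.

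At level $a_0$ we have $\psi_{a_0}=\xi$, while $\|\psi^\sharp_{a_0}-\xi\|\to0$ as $a_0\to\infty$. So the first claim holds at $a_0$ if $a_0$ is large. Assume that it holds at $a<J$. Let $b$ be the next element of $\cJ$, let $\nu$ be as in Definition \ref{def.aff}, and put $\Lambda=\ell_b/\ell_a$. At level $j$ we use Section \ref{s.one} with $\tau=\theta^{J-j}$.

\smallskip
\emph{Step 1: the weights.} As a function of $z$,
\[
\frac{Q_a}{\Lambda}=\frac{c_1(Z_\Lambda\psi_a,k_b)}{c_1(\psi_a,k_a)},
\]
and similarly for $Q_a^\sharp$. By Proposition \ref{one}(1) and \eqref{theta}, both $Q_a/\Lambda$ and $Q_a^\sharp/\Lambda$ are well defined and within $1/2$ of $1$ in $\cB$. By \eqref{source}, they differ by at most $C(E_a+\omega_a\ell_a^{r-1})$.

It follows from \eqref{A1} that the argument of $\chi$ in \eqref{weights} is at most $2\Lambda\theta^{-4(\nu-1)}\le1$ when $j>b-\nu$. It is at least $\frac12\Lambda\theta^{-4(\nu+1)}\ge2$ when $j<b-\nu$. Therefore
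\[
w_j=w_j^\sharp=0\quad(a<j<b-\nu),\qquad w_j=w_j^\sharp=1\quad(b-\nu<j\le b).
\]
If $b-\nu>a$, one level remains. By \eqref{cut}, its two weights have norm at most $W$, and
\begin{equation}\label{dw}
\|w_{b-\nu}-w_{b-\nu}^\sharp\|\le C\big(E_a+\omega_a\ell_a^{r-1}\big).
\end{equation}

\smallskip
\emph{Step 2: the charts stay close to affine.} Let $j$ satisfy $\max(a+1,b-\nu)\le j\le b$. Put $j'=a$ if $j=b-\nu$, and $j'=j-1$ otherwise. By Step 1, the recursion reads
\begin{equation}\label{rec}
\psi_j=U(Z_\lambda\psi_{j'},k_j,w_j),\qquad
\psi_j^\sharp=U(Z_\lambda\psi^\sharp_{j'},k_j^\sharp,w_j^\sharp),\qquad\lambda=\ell_j/\ell_{j'}.
\end{equation}
This is also correct at those $z$ where the weight vanishes, since $U(\psi,k,0)=\psi$. The level $j'$ satisfies \eqref{A2}, so $\lambda\le2\theta$ by \eqref{ratio}.

Suppose that the two charts at level $j'$ are within $2C_0\e$ of $\xi$. By \eqref{zoom} and \eqref{theta}, their images under $Z_\lambda$ are within $2\e$ of $\xi$. Also $k_j$ and $k_j^\sharp$ are within $2\e$ of $\id$. By Proposition \ref{one}(2), the charts at level $j$ are well defined and within $2C_0\e$ of $\xi$. By induction on $j$, the first claim holds at $b$.

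\smallskip
\emph{Step 3: contraction.} We have
\begin{equation}\label{entry}
E_{b-\nu}\le C\big(E_a+\omega_a\ell_a^{r-1}\big).
\end{equation}
This is trivial if $b-\nu=a$. Otherwise it follows from \eqref{rec}, Proposition \ref{one}(2), \eqref{source} and \eqref{dw}.

At the last $\nu$ levels both weights equal $1$. So Proposition \ref{one}(3) and \eqref{theta} give
\[
E_j\le\theta^{N-1}E_{j-1}+C_0\,\omega_a\ell_j^{r-1},\qquad b-\nu<j\le b.
\]
By \eqref{ratio}, $\ell_{b-i}\le(2/\theta)^i\ell_b\le\theta^{-2i}\ell_b$ for $0\le i\le\nu$. Since $N=4r$,
\[
E_b\le\theta^{(N-1)\nu}E_{b-\nu}+C_0\,\omega_a\ell_b^{r-1}\sum_{i\ge0}\theta^{(N-1)i-2(r-1)i}
\le\theta^{(4r-1)\nu}E_{b-\nu}+C\omega_a\ell_b^{r-1}.
\]
By \eqref{A1}, $(\ell_a/\ell_b)^{r-1}\le2^{r-1}\theta^{-4(r-1)\nu}$. Combining this with \eqref{entry}, we obtain
\[
\frac{E_b}{\ell_b^{r-1}}\le C\theta^{3\nu}\Big(\frac{E_a}{\ell_a^{r-1}}+\omega_a\Big)+C\omega_a.
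\]
Here $C$ does not depend on $\theta$, and $\nu\ge1$. Requiring $C\theta^3\le1/2$ gives \eqref{contr}.
\end{proof}

\section{Proof of main results}\label{s.main}

\subsection{Proof of Theorem \ref{main1} and its corollaries}

\begin{proof}[Proof of Theorem \ref{main1}]
It suffices to treat finite $r$, since $r=\infty$ then follows by a diagonal argument. It also suffices to find $h_n$ of class $C^r$, because analytic diffeomorphisms are dense in the topological group $\cD^r$.

If all the rotation numbers are rational, freeness makes the group finite. Averaging $dx$ over the group then gives a $C^r$ conjugacy to rotations.

Suppose that some $\rho(f_i)$ is irrational. If $r\ge2$, its conjugacy $K$ is affine at fine scales by Proposition \ref{prop.aff}. By \eqref{conj}, Theorem \ref{smooth} applies to lifts of $f_1,\dots,f_d$. The case $r=1$ is Lemma \ref{C1free}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.stab}]
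Suppose first that the action is free, which is automatic for $r\ge2$. For each $n$ in Theorem \ref{main1}, replace the $\rho(f_i)$ by close enough rational numbers. We get analytic actions with finite image which converge to the given action and are not conjugate to it. Actions of class $C^1$ which are not free are covered by Lemma \ref{C1blow}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.conn}]
The smoothly linearizable actions form a path-connected set containing the trivial action. By Theorem \ref{main1}, its closure contains every $C^2$ action with an irrational rotation number. It is proved in \cite{EN} that every $C^2$ action whose rotation numbers are all rational lies in the connected component of the trivial action.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

We use a theorem of Novikov \cite{No}; for a proof without the $C^2$ assumption, see \cite[Chapter VIII]{HH}. It states that if a transversely orientable codimension-one foliation of a closed manifold has no holonomy, then its lift to the universal cover has leaf space homeomorphic to $\R$.

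\begin{proof}[Proof of Theorem \ref{main2}]
Apply this theorem to $\cF$, or to its transverse orientation cover. We get a $C^r$ submersion $G:\widetilde M\to\R$ whose fibers are the lifted leaves. It is equivariant for an action $\Phi$ of $\Gamma=\pi_1(M)$ by $C^r$ diffeomorphisms of $\R$. Since there is no holonomy, the fixed set of each $\Phi(\gamma)$ is open, so it is empty or equal to $\R$. Thus $\Phi(\Gamma)$ acts freely, and it is abelian by H\"older's theorem. It is nontrivial, because a closed manifold has no submersion to $\R$.

After a $C^r$ change of coordinate on $\R$, we may assume that $R_1\in\Phi(\Gamma)$. Then $\Phi(\Gamma)\subset\cD^r$, and it induces a free action on $\T$. Let $h_n$ be lifts of the diffeomorphisms given by Theorem \ref{main1} for a finite generating set. The homomorphism $\rho\circ\Phi:\Gamma\to\R$ is a limit of homomorphisms to $\Q$. So we can choose nonzero homomorphisms $\rho_n:\Gamma\to\Q$ such that
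\[
\Phi_n(\gamma):=h_n\circ R_{\rho_n(\gamma)}\circ h_n^{-1}\longrightarrow\Phi(\gamma)\quad\text{in }C^r,\qquad\gamma\in\Gamma.
\]

We claim that there are $\Phi_n$-equivariant $C^r$ maps $G_n:\widetilde M\to\R$ converging to $G$ in $C^r$ on compact sets. This is the Ehresmann--Thurston argument. Cover $M$ by finitely many compact sets $V_i$, each contained in an open ball $B_i$. Suppose that the $G_n$ have been constructed over a neighborhood $O$ of $V_1\cup\dots\cup V_{i-1}$, independent of $n$. Let $\vartheta$ be a smooth function compactly supported in $O$ and equal to $1$ on a smaller neighborhood $O'$. On one lift of $B_i$, take $\vartheta G_n+(1-\vartheta)G$, and extend it to the other lifts by $\Phi_n$-equivariance. This agrees with $G_n$ over $O'\cap B_i$, and gives maps with the required properties over $O'\cup B_i$. The claim follows by induction on $i$.

For large $n$, the map $G_n$ is a submersion on a compact fundamental domain, and hence everywhere. It defines a foliation $\cF_n$ of $M$, and $\cF_n\to\cF$ in $C^r$. The map $h_n^{-1}\circ G_n$ descends to a $C^r$ submersion from $M$ to the circle $\R/\rho_n(\Gamma)$, which defines $\cF_n$. We approximate it in $C^r$ by a smooth submersion, and the latter is a fibration because $M$ is closed.
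\end{proof}

\appendix
\section{Actions of class $C^1$}

Consider a $C^1$ action of $\Z^d$ with an irrational rotation number. It has a unique invariant probability measure. Its primitive $H:\R\to\R$ is continuous and nondecreasing, and $H\circ g=H+\rho(g)$ for every lift $g$ of an element of the group. We call the interiors of the nontrivial fibers of $H$ \emph{gaps}.

\begin{lem}\label{C1free}
If the action is free, it is a $C^1$-limit of $C^1$ conjugates of the corresponding action by rotations.
\end{lem}

\begin{proof}
The lifts permute the gaps freely. So there is an invariant function $\pi:\R\to(-1,1)$ which maps each gap increasingly onto $(-1,1)$ and vanishes elsewhere. Let $\kappa(u)=\frac12e^{-|u|}$, with distribution function $\bar\kappa$. For $L,t>0$, put
\[
T_y(x)=\frac{y-H(x)}{t}-L\pi(x),\qquad
K(y)=\int_\R\big(\bar\kappa(T_y(x))-\mathbf 1_{\{x<0\}}\big)\,dx.
\]
Then $K\in\cD^1$ and $DK(y)=t^{-1}\int\kappa(T_y(x))\,dx$. Let $\mathbb P_y$ be the probability measure with density proportional to $\kappa\circ T_y$. Since $T_{y+\rho(g)}\circ g=T_y$, the map $\tilde g=K\circ R_{\rho(g)}\circ K^{-1}$ satisfies
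\[
D\tilde g(K(y))=\int Dg\,d\mathbb P_y.
\]
Moreover $\tilde g-g$ vanishes somewhere, since $\tilde g$ is conjugate to a translation and $\rho(\tilde g)=\rho(g)$. It is therefore enough to show the following: given $\eta>0$, for $L$ large and then $t$ small, $\mathbb P_y\{|x-K(y)|>\eta\}\le\eta$ for all $y$.

Fix $L$, and consider sequences $t_n\to0$ and $y_n\to y$. Let $I=[x_-,x_+]=H^{-1}(y)$. Outside any neighborhood of $I$, the mass of $\kappa\circ T_{y_n}$ is exponentially smaller than on a smaller neighborhood. So the measures $\mathbb P_{y_n}$ concentrate on $I$, and the points $K(y_n)$ accumulate on $I$. This suffices if $|I|<\eta/2$.

Only finitely many fibers $I$ remain, modulo $1$. For these we may assume that $(y_n-y)/t_n\to u\in[-\infty,+\infty]$.

If $u$ is finite, dominated convergence shows that $\mathbb P_{y_n}$ tends to the measure on $I$ with density proportional to $\kappa(u-L\pi)$. Likewise $K(y_n)\to x_-+\int_I\bar\kappa(u-L\pi)\,dx$.

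If $u=+\infty$, then $K(y_n)\to x_+$. On $(-\infty,x_+]$ the density of $\mathbb P_{y_n}$ is eventually proportional to $e^{(H-y)/t_n+L\pi}$. So every limit of $\mathbb P_{y_n}$ is a convex combination of the Dirac mass at $x_+$ and of the measure on $I$ with density proportional to $e^{L\pi}$. The case $u=-\infty$ is symmetric.

Extend $\pi$ continuously from the gap to $I$. As $L\to\infty$, the limit measures and the limit points all concentrate, uniformly in $u$, at the point of $I$ where $\pi$ is closest to $u/L$. This proves the claim.
\end{proof}

The last lemma is a variant of Denjoy's construction, using Yoccoz's equivariant family of interval maps.

\begin{lem}\label{C1blow}
Whether or not it is free, the action is a $C^1$-limit of actions which are not topologically conjugate to it.
\end{lem}

\begin{proof}
We work on $\T$. Let $X\subset\T$ be the countable set of values of $H$ on the gaps. Up to an isometry of $\T$, it is an invariant of topological conjugacy. Let $\Gamma\subset\T$ be the group of rotation numbers, with word length $|\cdot|$ in the generators $\rho(f_i)$. Take $y\notin X$ and $x=H^{-1}(y)$, and index the orbit of $x$ by $\Gamma$.

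Elements of rotation number $0$ fix the minimal set pointwise, so they have derivative $1$ on it. Hence $a_\gamma=Dg(x)$ depends only on $\gamma=\rho(g)$. On the minimal set we have $\log Df_i^n=o(|n|)$ uniformly. For rational $\rho(f_i)$ this follows from the previous remark. For irrational $\rho(f_i)$ it follows from unique ergodicity and $\int Df_i^n=1$. Thus $\log a_\gamma=o(|\gamma|)$.

Given $\delta>0$, we can therefore choose a concave increasing function $\sigma$, with slopes at most $\delta$ and tending to $0$, such that $\sum_\gamma a_\gamma e^{-\sigma(|\gamma|)}<\infty$. Replace the orbit point $x_\gamma$ by an interval, parametrized by $s\in[-\infty,\infty]$ with length element
\[
\frac{\eta\,a_\gamma\,ds}{e^{2\sigma(|\gamma|)}+s^2},
\]
and let the group act on the new intervals by preserving $s$. We obtain an action of $\Z^d$ on a circle of length $1+O(\eta)$. On the interval of index $\gamma$, the new $f_i$ has derivative
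\[
Df_i(x_\gamma)\,\frac{e^{2\sigma(|\gamma|)}+s^2}{e^{2\sigma(|\gamma+\rho(f_i)|)}+s^2}.
\]
The last factor lies in $[e^{-2\delta},e^{2\delta}]$. It tends to $1$ as $|s|\to\infty$, and also uniformly as $|\gamma|\to\infty$. So this expression, extended by $Df_i$ off the new intervals, is continuous, and the new map is its primitive. After rescaling, the new action is $C^1$ and tends to the old one as $\eta\to0$ and then $\delta\to0$.

The new invariant is $X\cup(y+\Gamma)$. If $X$ is empty, we are done. Otherwise, only countably many isometries $\iota$ satisfy $\iota(X)\supset X$, and we choose $y$ outside all the corresponding sets $\iota(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} Benhenda, Mostapha, \textit{Circle diffeomorphisms: quasi-reducibility and commuting diffeomorphisms}, Nonlinearity 25 (2012).

\bibitem{BE} Bonatti, Christian, and Eynard-Bontemps, H\'el\`ene, \textit{Connectedness of the space of smooth actions of $\Z^n$ on the interval}, Ergodic Theory and Dynamical Systems 36 (2016), arXiv:1209.1601.

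\bibitem{BG} Bonatti, Christian, and Guelman, Nancy, \textit{Smooth conjugacy classes of circle diffeomorphisms with irrational rotation number}, Fundamenta Mathematicae 227 (2014), arXiv:1207.2508.

\bibitem{Ca} Caffarelli, Luis A., \textit{Interior a priori estimates for solutions of fully non-linear equations}, Annals of Mathematics 130 (1989): 189--213.

\bibitem{ET} Eliashberg, Yakov, and Thurston, William, \textit{Confoliations}, University Lecture Series 13, American Mathematical Society (1998).

\bibitem{EN} Eynard-Bontemps, H\'el\`ene, and Navas, Andr\'es, \textit{The space of $C^{1+ac}$ actions of $\Z^d$ on a one-dimensional manifold is path-connected}, Advances in Mathematics (2025), arXiv:2306.17731.

\bibitem{FK} Fayad, Bassam, and Khanin, Konstantin, \textit{Smooth linearization of commuting circle diffeomorphisms}, Annals of Mathematics 170 (2009): 961--980.

\bibitem{HH} Hector, Gilbert, and Hirsch, Ulrich, \textit{Introduction to the Geometry of Foliations, Part B}, Vieweg (1983).

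\bibitem{He} Herman, Michael R., \textit{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publications Math\'ematiques de l'IH\'ES 49 (1979): 5--233.

\bibitem{HPZ} Hou, Xuanji, Pan, Yi, and Zhou, Qi, \textit{Dynamical classification of analytic one-frequency quasi-periodic $\mathrm{SO}(3,\R)$-cocycles}, arXiv:2311.17537 (2023).

\bibitem{Mo} Moser, J\"urgen, \textit{On commuting circle mappings and simultaneous Diophantine approximations}, Mathematische Zeitschrift 205 (1990): 105--121.

\bibitem{Na18} Navas, Andr\'es, \textit{Group actions on 1-manifolds: a list of very concrete open questions}, Proceedings of the International Congress of Mathematicians (2018), arXiv:1712.06462.

\bibitem{NT} Navas, Andr\'es, and Triestino, Michele, \textit{On the invariant distributions of $C^2$ circle diffeomorphisms of irrational rotation number}, Mathematische Zeitschrift 274 (2013): 315--321.

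\bibitem{No} Novikov, Sergei P., \textit{Topology of foliations}, Transactions of the Moscow Mathematical Society 14 (1965): 268--304.

\bibitem{Pe} Petkovi\'c, Boris, \textit{Simultaneous renormalization of commuting circle diffeomorphisms}, arXiv:2610.05049 (2026).

\bibitem{RR} Rosenberg, Harold, and Roussarie, Robert, \textit{Some remarks on stability of foliations}, Journal of Differential Geometry 10 (1975): 207--219.

\bibitem{Sa} Sacksteder, Richard, \textit{Foliations and pseudogroups}, American Journal of Mathematics 87 (1965): 79--102.

\bibitem{Ti} Tischler, David, \textit{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970): 153--154.

\bibitem{Y84} Yoccoz, Jean-Christophe, \textit{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Annales scientifiques de l'\'Ecole Normale Sup\'erieure 17 (1984): 333--359.

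\bibitem{Y95} Yoccoz, Jean-Christophe, \textit{Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle}, Ast\'erisque 231 (1995): 89--242.

\end{thebibliography}
\end{document}
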